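\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\def\theenumi{(\alph{enumi})}
\def\labelenumi{\theenumi}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{setup}[thm]{Setup}
\newtheorem{point}[thm]{}
\newtheorem{rem}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\SC}{\mathscr{C}}
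\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\olK}{{\overline{K}}}
\newcommand{\dal}{\langle\!\langle}
\newcommand{\dar}{\rangle\!\rangle}
\newcommand{\open}{^\circ}
\newcommand{\step}[1]{\medskip\noindent{\bfseries Step~#1.}\ }
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{A Short Proof of Crystalline Chebotar\"ev Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the Chebotar\"ev density theorems of Hartl and P\'al, which also establishes their conjecture in general. Let $Y$ be a closed, conjugation invariant subset of the monodromy group of an arbitrary convergent or overconvergent $F$-isocrystal on a smooth geometrically irreducible variety over a finite field. We show that the closed points with Frobenius class in $Y$ have Dirichlet density equal to the proportion of connected components contained in $Y$. The main step is a compactness argument with Dwork's operators on affine space. It takes the place of the Langlands correspondence, or of D'Addezio's parabolicity theorem, in the earlier proofs. It also yields the parabolicity conjecture for convergent $F$-isocrystals over finite fields.
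\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{SectIntro}

Let $U$ be a smooth, geometrically irreducible, quasi-compact scheme of dimension $d\ge1$ over a finite field $\BF_q$ of characteristic $p$, and write $|U|$ for its set of closed points. Chebotar\"ev's theorem describes how the Frobenius classes of these points are distributed in a finite quotient of the \'etale fundamental group $\pi_1(U)$. Hartl and P\'al \cite{HP} asked for its analog in the monodromy group of an $F$-isocrystal. The classical theorem does not apply directly, because only unit-root $F$-isocrystals come from representations of $\pi_1(U)$.

To state their question, fix a finite totally ramified extension $K$ of $W(\BF_q)[\frac1p]$ with algebraic closure $\olK$. All $F$-isocrystals are taken with respect to the $q$-Frobenius, lifted to the identity of $K$. Throughout the article, $\SC(U)$ stands \emph{either} for the category of convergent \emph{or} for the category of overconvergent $F$-isocrystals on $U$ with coefficients in $\olK$. An object $\CF\in\SC(U)$ generates a neutral Tannakian sub-category $\dal\CF\dar$ of $\SC(U)$, whose Tannakian group is the \emph{monodromy group} $\Gr(\CF/U)$. Each $x\in|U|$ determines a conjugacy class $\Frob_x(\CF)$ in this group; see \ref{PointSlopes}.

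\begin{con}[{\cite[Conjectures~1.1 and 1.2]{HP}}]\label{MainConj}
Let $\CF\in\SC(U)$, let $S\subset|U|$, and let $Y_S$ be the Zariski-closure of $\bigcup_{x\in S}\Frob_x(\CF)$.
\begin{enumerate}
\item If $S$ has upper Dirichlet density one, then $Y_S=\Gr(\CF/U)$.
\item If $S$ has positive upper Dirichlet density, then $Y_S$ contains a connected component of $\Gr(\CF/U)$.
\end{enumerate}
\end{con}

The main results of \cite{HP} establish this for constant $F$-isocrystals, for direct sums of isoclinic convergent ones, for semi-simple overconvergent ones, and for semi-simple convergent ones with an overconvergent extension. We obtain all these cases, and the remaining ones, from a single statement.

\begin{thm}\label{ThmMain}
Let $\CF\in\SC(U)$ be arbitrary and put $G=\Gr(\CF/U)$. Let $Y\subset G$ be Zariski-closed and invariant under conjugation, and let $c(Y)$ be the number of connected components of $G$ contained in $Y$. Then the set $\{x\in|U|\colon\Frob_x(\CF)\subset Y\}$ has Dirichlet density $c(Y)/\#(G/G\open)$.
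\end{thm}

Taking $Y=Y_S$ shows that the upper Dirichlet density of $S$ is at most $c(Y_S)/\#(G/G\open)$. This gives the following

\begin{cor}\label{CorMain}
Conjecture~\ref{MainConj} holds for all convergent and all overconvergent $F$-isocrystals.
\end{cor}

For a non-empty open subscheme $V\subset U$ and $\CM\in\SC(U)$, let $\CM_V$ be the \emph{convergent} $F$-isocrystal on $V$ induced by $\CM$. The difficulty in Theorem~\ref{ThmMain} is that $\CM_V$ can have more subobjects than $\CM$. They are controlled by the next result.

\begin{thm}\label{ThmSlope}
Let $0\ne\CM\in\SC(U)$ have largest generic slope $s$. Let $V\subset U$ be a non-empty open subscheme and let $\CN\subset\CM_V$ be a subobject which has $s$ among its generic slopes. Then there is a subobject $\CM'\subset\CM$ in $\SC(U)$ which has $s$ among its generic slopes and satisfies $\CM'_V\subset\CN$.
\end{thm}

In the overconvergent case this is the dual form of a theorem of D'Addezio, and we give a new, elementary proof of it. The same proof covers the convergent case. As a by-product we obtain in Theorem~\ref{ThmParabolic} the parabolicity conjecture for convergent $F$-isocrystals \cite[Conjecture~1.9]{HP}. It follows that the four statements compared in \cite[Theorem~1.8]{HP} are all true.

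\begin{point}{\bfseries About the proof.}
Choose $V$ such that $\CF_V$ has a slope filtration. After twisting, the graded pieces are representations of $\pi_1(V)$. This gives a compact subgroup $\Gamma\subset G$, and an element $\tau\in G$ acting by $p^s$ in slope $s$, such that $\Frob_x(\CF)$ meets $\Gamma\tau^{\deg(x)}$. There are then three steps.
\begin{enumerate}
\item[(1)] We prove Theorem~\ref{ThmSlope} by repeatedly taking Frobenius components of a generic section of $\CN$. This lowers degrees. The components do not tend to zero, because $\CN$ attains the largest slope. A limit of such components is a section of $\CM$.
\item[(2)] By Chevalley's theorem, (1) implies that $\Gamma$ and $\tau$ generate a Zariski-dense subgroup of the centralizer of $\tau$. A tangent space computation shows that the conjugates of any component of this centralizer are dense in a component of $G$.
\item[(3)] If a regular function vanishes at $g\tau^n$ with $g\in\Gamma$ and $n$ large, then its leading term is $p$-adically small at $g$. So $g$ is close to a set of Haar measure zero, and the classical Chebotar\"ev theorem applies.
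\end{enumerate}
The results on $F$-isocrystals that we quote are listed in Subsection~\ref{SubSectFacts}. No result of \cite{HP} or \cite{CT} is used. The proof of Theorem~\ref{ThmMain} needs no companions, no weights, no full faithfulness theorem, no $p$-adic point counting, and no structure theory of reductive groups.
\end{point}

\begin{point}{\bfseries Relation to earlier work.}
Hartl and P\'al treat direct sums of isoclinic objects by combining a Mordell--Lang type theorem, an effective Chebotar\"ev theorem, and estimates of Oesterl\'e. They pass to the other cases either through the Langlands correspondence and equidistribution, or through D'Addezio's parabolicity theorem \cite{DAddezio} and a theory of maximal quasi-tori. Cadoret and Tamagawa \cite{CT} prove Conjecture~\ref{MainConj} for all overconvergent $F$-isocrystals using companions. Building on the isoclinic case of \cite{HP}, they also prove it for convergent $F$-isocrystals satisfying a weak form of parabolicity; see the comparison in \cite[1.13]{HP}. To our knowledge the general convergent case was open. We take from \cite{HP} the plan of restricting to $V$ and twisting the graded pieces into unit-root objects. We do not reprove the equidistribution theorem of \cite{HP}.

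For overconvergent objects, Theorem~\ref{ThmSlope} is dual to \cite[Theorem~1.2.2]{DAddezio}, and on curves it is essentially due to Tsuzuki \cite{TsuzukiMS}. Those proofs rest on de Jong's reverse slope filtration \cite{deJong} and, in higher dimension, on a Lefschetz theorem. They work over every perfect field, whereas we use that $\BF_q$ is finite. The idea of converting such a statement into one on monodromy groups by Chevalley's theorem is D'Addezio's.

The operators in step~(1) go back to Dwork \cite{Dwork}. That they push functions into a finite or compact set is the mechanism behind Christol's theorem \cite{Christol} and behind Colmez's compact submodules of $(\varphi,\Gamma)$-modules \cite{Colmez}. Our contribution is to apply it to Theorem~\ref{ThmSlope}. Differentiating the conjugation map as in step~(2) is classical, and an instance due to Knop appears in \cite[\S\,7.1]{HP}. For Galois representations, the use of null sets as in step~(3) is due to Serre \cite{Serre81}, and the analog of Theorem~\ref{ThmMain} is in Rajan \cite{Rajan}.
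\end{point}

\begin{point}{\bfseries Plan of the article.}
Section~\ref{SectPrelim} recalls the facts we need and constructs $\Gamma$ and $\tau$. Section~\ref{SectSlope} proves Theorem~\ref{ThmSlope}, and Section~\ref{SectChebo} proves Theorem~\ref{ThmMain}. Section~\ref{SectParabolic} treats parabolicity and is not needed for the density theorem.
\end{point}

\begin{notn}
Let $\CO$ be the valuation ring of $K$ and $\varpi$ a uniformizer. The valuation $v$ of $\olK$ is normalized by $v(p)=1$. We fix a homomorphism $\BQ\to\olK^\times$, $s\mapsto p^s$, sending $1$ to $p$. Algebraic groups over $\olK$ are identified with their $\olK$-points. We write $G\open$ for the identity component and $Z_G(\tau)$ for the centralizer of $\tau$. \emph{Chevalley's theorem} \cite[II.5.1]{Borel} says that each closed subgroup of a linear algebraic group is the stabilizer of a line in some representation.

The \emph{Dirichlet density} of $S\subset|U|$ is the limit of $\sum_{x\in S}q^{-z\deg(x)}\big/\log\frac{1}{z-d}$ for $z\searrow d$, and the \emph{upper} Dirichlet density is the limit superior. Finite sets and proper closed subschemes have density zero. Let $\Fr_x\in\pi_1(U)$ be a geometric Frobenius element at $x$. The \emph{classical Chebotar\"ev theorem} \cite[Theorem~7]{Serre63} concerns a conjugation invariant subset $B$ of a finite quotient $Q$ of $\pi_1(U)$. It states that $\Fr_x$ has image in $B$ for a set of $x$ of Dirichlet density $\#B/\#Q$.
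\end{notn}

\section{Preliminaries on $F$-Isocrystals}\label{SectPrelim}

\subsection{Standard Facts}\label{SubSectFacts}

A general reference is \cite[\S\S\,2--4]{KedlayaNotes}.

\begin{point}\label{PointRestrict}{\bfseries Coefficients and restriction.}
An object of $\SC(U)$ is given by a $K$-linear $F$-isocrystal with an action of a finite extension $E\subset\olK$ of $K$. Any finite diagram is defined over one such $E$. Objects and morphisms glue along finite open coverings of $U$. The functor $\CM\mapsto\CM_V$ is an exact tensor functor which preserves ranks, so it is faithful. Hence two subobjects of $\CM$ satisfy $\CM_1\subset\CM_2$ as soon as $(\CM_1)_V\subset(\CM_2)_V$, as one sees from the map $\CM_1\to\CM/\CM_2$.
\end{point}

\begin{point}\label{PointSlopes}{\bfseries Frobenius classes and slopes.}
Let $x\in|U|$ have degree $n$. The fiber at an $\BF_{q^n}$-point above $x$ is a $\olK$-valued fiber functor $\omega_x$, and $F^n$ is a tensor automorphism of it. All $\olK$-valued fiber functors on $\dal\CF\dar$ are isomorphic \cite[Theorem~3.2]{DM}. So any of them can be used to define $\Gr(\CF/U)$, and $F^n$ gives a well defined conjugacy class $\Frob_x(\CF)$.

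The \emph{slopes} of $\CF$ at $x$ are the numbers $v(\lambda)/n$ for the eigenvalues $\lambda$ of $F^n$ on $\omega_x(\CF)$. At any geometric point, the Dieudonn\'e--Manin theorem provides an integer $m\ge1$ and a basis of the fiber of the underlying $K$-linear object with $F^my_i=\varpi^{a_i}y_i$. The slopes there are the numbers $v(\varpi^{a_i})/m$. The two definitions agree above closed points. The slopes at a geometric generic point are the \emph{generic slopes}.

By the theorems of Grothendieck and Katz \cite{Katz}, \cite[Theorem~3.12, Corollary~4.2]{KedlayaNotes}, the slopes of $\CF$ are constant on some non-empty open $V$, and then $\CF_V$ has a \emph{slope filtration}. This is an increasing filtration indexed by $\BQ$ whose graded piece $\gr_s\CF_V$ is isoclinic of slope $s$, that is, has all slopes equal to $s$.
\end{point}

\begin{point}\label{PointCrew}{\bfseries Unit-root objects.}
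By Crew \cite[Theorem~2.1, Remark~2.2.4]{Crew87}, the $K$-linear convergent $F$-isocrystals on $V$ which are isoclinic of slope $0$ are tensor equivalent to the continuous $K$-linear representations of $\pi_1(V)$. The same then holds with coefficients in $E$ or $\olK$. The equivalence commutes with pullback to a closed point $x$ of degree $n$, where it has the following form. Let $\breve K$ be the completed maximal unramified extension of $K$, let $\varphi$ be its $q$-Frobenius, and let $K_n$ be the fixed field of $\varphi^n$. The fiber $D$ at $x$ is sent to $W=(D\otimes_{K_n}\breve K)^{F\otimes\varphi=1}$, with $\Fr_x$ acting as $1\otimes\varphi^{-n}$, and one has $W\otimes_K\breve K=D\otimes_{K_n}\breve K$.
\end{point}

\begin{point}\label{PointAffine}{\bfseries Reduction to affine space.}
The scheme $U$ is covered by open subschemes which are finite \'etale over $\BA^d_{\BF_q}$; see \cite{KedlayaCovers} or \cite[Remark~2.9]{KedlayaNotes}. For a finite \'etale surjection $h$, the functor $h^*$ has an exact right adjoint $h_*$, compatible with $\CM\mapsto\CM_V$; see \cite[1.7]{Crew92} and \cite[\S\,5]{TsuzukiDuke}. A geometric fiber of $h_*\CM$ is the sum of the fibers of $\CM$ above it, so $h_*$ preserves the set of generic slopes.

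Write $t=(t_1,\ldots,t_d)$. Let $R$ be the Tate algebra $K\langle t\rangle$ in the convergent case, and its subring $K\langle t\rangle^\dagger$ of overconvergent series in the overconvergent case. The subring $R\open\subset R$ of series with coefficients in $\CO$ is noetherian; see \cite{Fulton} for the overconvergent case. Let $\sigma$ be the $K$-linear Frobenius lift with $\sigma(t_i)=t_i^q$. A $K$-linear (over)convergent $F$-isocrystal on $\BA^d_{\BF_q}$ is the same as a finitely generated $R$-module $M$ with an integrable connection and a horizontal isomorphism $\sigma^*M\to M$; see \cite[\S\,2.5]{Berthelot} or \cite[Theorem~A.7]{TsuzukiMS}. We view this isomorphism as a $\sigma$-linear map $F$. For $f\in\CO[t]\smallsetminus\varpi\CO[t]$, convergent $F$-isocrystals on $\{f\ne0\}\subset\BA^d_{\BF_q}$ have the same description over $A_f=\CO[t,\frac1f]^\wedge[\frac1p]$. Over these rings, finitely generated modules with an integrable connection are projective.
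\end{point}

\subsection{Representatives of the Frobenius Classes}

\begin{setup}\label{Setup}
Let $\CF\in\SC(U)$ and let $V\subset U$ be non-empty and open such that $\CF_V$ has a slope filtration. Direct sums, tensor products, duals and subquotients inherit slope filtrations. So every $\CN\in\dal\CF_V\dar$ has one, and morphisms respect them. For $x\in|V|$, group the generalized eigenspaces of $F^{\deg(x)}$ by the valuation of the eigenvalue. This splits the filtration on the fiber and gives a natural isomorphism
\begin{equation}\label{EqSplit}
\omega_x(\CN)\;\cong\;\bigoplus_s\omega_x(\gr_s\CN),
\end{equation}
compatible with tensor products and Frobenius. In particular, $\bigoplus_s\gr_s$ is an exact tensor functor.

Let $\omega^s(\CN)$ be the $\olK$-linear representation of $\pi_1(V)$ attached by \ref{PointCrew} to $\gr_s\CN$ with its Frobenius multiplied by $p^{-s}$, and put $\omega=\bigoplus_s\omega^s$. For $\CM\in\dal\CF\dar$ we write $\omega(\CM)$ for $\omega(\CM_V)$, and likewise for $\omega^s$. This is a fiber functor, and from now on we take
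\[
G\;=\;\Gr(\CF/U)\;=\;\Aut^\otimes(\omega|_{\dal\CF\dar})\;\subset\;\GL(\omega(\CF)).
\]
The action of $\pi_1(V)$ on $\omega$ is a homomorphism $\rho\colon\pi_1(V)\to G$. In a suitable basis, its image $\Gamma$ is a compact subgroup of $\GL_r(E)$ for a finite extension $E/K$. Multiplication by $p^s$ on $\omega^s$ defines an element $\tau\in G$, which commutes with $\Gamma$.
\end{setup}

\begin{lemma}\label{LemmaFrob}
For every $x\in|V|$ the element $\rho(\Fr_x)\tau^{\deg(x)}$ lies in $\Frob_x(\CF)$.
\end{lemma}

\begin{proof}
Let $n=\deg(x)$. In \ref{PointCrew} the map $F^n\otimes\varphi^n$ is the identity on $W$, so $\Fr_x$ acts on $W$ as the linear map $F^n\otimes1$. Apply this to the twisted graded pieces and extend scalars to the completion $\BC_p$ of $\olK$. Together with \eqref{EqSplit}, this gives an isomorphism of fiber functors $\omega\otimes\BC_p\cong\omega_x\otimes\BC_p$ which carries $\rho(\Fr_x)\tau^n$ to $F^n$. Finally, two elements of $G$ which are conjugate over $\BC_p$ are conjugate over $\olK$ by the Nullstellensatz.
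\end{proof}

\section{Subobjects Attaining the Largest Slope}\label{SectSlope}

\subsection{A Formulation in Terms of Frobenius Modules}

We keep the notation of \ref{PointAffine}. Let $\CE$ be the completion of the field $K(t)$ for the Gau{\ss} norm $|\,.\,|$. Its valuation ring $\CO_\CE$ is the completion of $\CO[t]_{(\varpi)}$, and its residue field is $\BF_q(t)$. We have $R\subset A_f\subset\CE$, and $\sigma$ extends to an isometric endomorphism of $\CE$.

Let $D$ be a finite dimensional $\CE$-vector space with a $\sigma$-linear map $F$ whose image spans $D$. Sending each $t_i$ to its Teichm\"uller lift embeds $\CE$ isometrically and Frobenius equivariantly into $K\otimes_{W(\BF_q)}W\bigl(\overline{\BF_q(t)}\bigr)$. The \emph{slopes} of $D$ are those of its base change to this field. If $D$ comes from an $F$-isocrystal, they are the generic slopes of the latter. Computing in a Dieudonn\'e--Manin basis as in \ref{PointSlopes} gives two facts.
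\begin{enumerate}
\item[(S1)] If all slopes of $D$ are $\ge0$, then the sequence $(F^ny)_{n\ge0}$ is bounded for each $y\in D$.
\item[(S2)] If $F^ny\to0$ for all $y$ in a spanning set of $D$, then all slopes of $D$ are $>0$.
\end{enumerate}
Theorem~\ref{ThmSlope} reduces to the following statement, in which no connection appears.

\begin{prop}\label{PropKey}
Let $M$ be a finitely generated projective $R$-module with an isomorphism $\sigma^*M\to M$, and let $N\subset M_\CE:=M\otimes_R\CE$ be an $F$-stable $\CE$-subspace. Suppose that all slopes of $M_\CE$ are $\le0$ and that $0$ is a slope of $N$. Then $M\cap N\ne0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{ThmSlope}]
Multiplying Frobenius by $p^{-s}$, we assume $s=0$. By \ref{PointRestrict} we may shrink $V$ at any time.

\step{1} Suppose that there is a finite \'etale map $h\colon U\to\BA^d_{\BF_q}$. We construct a non-zero subobject $\CM'\subset\CM$ with $\CM'_V\subset\CN$.

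Let $\CM$ and $\CN$ be defined over $E$. It is enough to find a $K$-linear such subobject, since we can replace it by the sum of its translates under $E$. So we forget the action of $E$. As $h(U\smallsetminus V)$ is a proper closed subset, we may assume that $V=h^{-1}\{f\ne0\}$ for some $f$. Then $h_*\CM$ corresponds to an $R$-module $M$, and $h_*\CN$ corresponds to a submodule $N_f\subset M\otimes_RA_f$ with projective quotient. Therefore
\[
M'\;:=\;M\cap N_f\;=\;M\cap(N_f\otimes_{A_f}\CE),
\]
and this is non-zero by Proposition~\ref{PropKey}.

The $R$-module $M'$ is stable under $F$ and under the connection, so $M'$ and $M/M'$ are projective. The map $\sigma^*(M/M')\to M/M'$ is a surjection of projective modules of equal rank, hence bijective. So $\sigma^*M'\to M'$ is bijective as well. Thus $M'$ defines a non-zero subobject $\CG\subset h_*\CM$ whose restriction to $\{f\ne0\}$ lies in $h_*\CN$. The adjoint map $h^*\CG\to\CM$ is non-zero, and over $V$ it factors through $\CN$. We let $\CM'$ be its image.

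\step{2} We prove the theorem for $U$ as in Step~1. Let $\CM'$ be the largest subobject of $\CM$ with $\CM'_V\subset\CN$. If $0$ were not a generic slope of $\CM'$, it would be one of $\CN/\CM'_V$. Step~1, applied to $\CN/\CM'_V\subset(\CM/\CM')_V$, would then contradict the maximality of $\CM'$.

\step{3} Let $U$ be arbitrary. Consider all subobjects of restrictions of $\CN$ to non-empty open subschemes of $V$ which have $0$ among their generic slopes, and replace $\CN$ by one of minimal rank. Cover $U$ by finitely many non-empty open subschemes $U_i$ as in Step~1, and shrink $V$ so that it lies in all of them. Step~2 gives subobjects $\CM_i\subset\CM|_{U_i}$ in $\SC(U_i)$ which have the generic slope $0$ and satisfy $(\CM_i)_V\subset\CN$. By minimality, $(\CM_i)_V=\CN$ for all $i$. So the $\CM_i$ agree on overlaps by \ref{PointRestrict}, and they glue to the required $\CM'$.
\end{proof}

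\subsection{Proof of Proposition~\ref{PropKey}}

For $n\ge1$ let $I_n=\{0,\ldots,q^n-1\}^d$. The monomials $t^\alpha$ with $\alpha\in I_n$ form a basis of $\BF_q(t)$ over its subfield of $q^n$-th powers. Since $\CE$ is complete, each $a\in\CE$ has a unique expansion
\begin{equation}\label{EqExpand}
a\;=\;\sum_{\alpha\in I_n}t^\alpha\sigma^n(a_\alpha)\quad\text{with }a_\alpha\in\CE,\qquad\text{and}\qquad|a|\;=\;\max_\alpha|a_\alpha|.
\end{equation}
For $a\in\CO_\CE$ and $j\ge1$, let $\deg_j(a)\in\{0,1,\ldots,\infty\}$ be the least $k$ such that $a$ is congruent modulo $\varpi^j$ to a polynomial in $\CO[t]$ of total degree $\le k$. It is $\infty$ if there is no such polynomial. Then $\deg_j(a+b)\le\max\{\deg_j(a),\deg_j(b)\}$ and
\begin{equation}\label{EqDegRules}
\deg_j(ab)\le\deg_j(a)+\deg_j(b),\qquad\deg_j(\sigma(a))\le q\deg_j(a),\qquad\deg_j(a_\alpha)\le q^{-n}\deg_j(a).
\end{equation}
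For the last inequality, note that \eqref{EqExpand} respects congruences modulo $\varpi^j$ and that $t^{\alpha+q^n\beta}=t^\alpha\sigma^n(t^\beta)$. Moreover, for $a\in\CO_\CE$ we have
\begin{equation}\label{EqMember}
a\in K\langle t\rangle\iff\deg_j(a)<\infty\text{ for all }j,\qquad
a\in K\langle t\rangle^\dagger\iff\sup_j\,\deg_j(a)/j<\infty.
\end{equation}
For vectors and matrices, $|\,.\,|$ and $\deg_j$ denote the maximum over the entries.

\begin{proof}[Proof of Proposition~\ref{PropKey}]
We construct elements of $N$ which stay away from zero and have bounded degrees, and then take a limit.

\step{1} \emph{Coordinates.} The dual $M^\vee$ carries the Frobenius with $\langle Fe,Fm\rangle=\sigma\langle e,m\rangle$, and its slopes are $\ge0$. Take finitely many generators of $M^\vee$, and let $\Lambda$ be the $R\open$-module spanned by their images under all $F^n$ with $n\ge0$. It is bounded by (S1). If we write $M^\vee$ as a direct summand of $R^a$, then $\Lambda\subset\varpi^{-c}(R\open)^a$ for some $c$. As $R\open$ is noetherian, $\Lambda$ has finitely many generators $e_1,\ldots,e_r$. Let $e$ be the column with these entries. Since $F\Lambda\subset\Lambda$, there is a matrix $C$ over $R\open$ with $Fe=Ce$. Then
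\[
F^ne\;=\;C_ne\qquad\text{for}\qquad C_n\;:=\;\sigma^{n-1}(C)\cdots\sigma(C)\,C,
\]
and \eqref{EqDegRules} gives $\deg_j(C_n)\le(1+q+\ldots+q^{n-1})\deg_j(C)\le q^n\deg_j(C)$.

For $m\in M_\CE$ let $[m]\in\CE^r$ be the column with entries $\langle e_i,m\rangle$. The $e_i$ generate $M^\vee$ over $R$. Hence the $\CE$-linear map $m\mapsto[m]$ is injective, and $m\in M$ if and only if $[m]\in R^r$.

The subspace $N$ is spanned by $F^nN$ for reasons of dimension. So by \eqref{EqExpand} every $m\in N$ can be written as $m=\sum_{\alpha\in I_n}t^\alpha F^n(m_\alpha)$ with $m_\alpha\in N$. Pairing this with $F^ne$ yields
\begin{equation}\label{EqComponents}
C_n[m]\;=\;\sum_{\alpha\in I_n}t^\alpha\sigma^n([m_\alpha]).
\end{equation}

\step{2} \emph{A starting vector.} The images of the $e_i$ span the quotient $N^\vee$ of $M_\CE^\vee$, which has the slope $0$. By (S2) the images of the $F^ne_i$ in $N^\vee$ do not all tend to zero. Hence there is a $w\in N$ for which $C_n[w]$ does not tend to zero. We scale $w$ so that $|[w]|\le1$, and fix $\epsilon>0$ such that $|C_n[w]|\ge\epsilon$ for infinitely many $n$.

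\step{3} \emph{Lowering degrees.} Let $k\ge1$. Clearing denominators modulo $\varpi^k$, we find $b\in\CO[t]$ with $|b|=1$ such that $m:=bw$ satisfies $\deg_k([m])<\infty$. Choose $n$ with $q^n\ge\deg_k([m])$ and $|C_n[m]|=|C_n[w]|\ge\epsilon$. Let $w_k\in N$ be one of the $m_\alpha$ in \eqref{EqComponents} for which $|[m_\alpha]|$ is maximal. Then \eqref{EqExpand} and \eqref{EqDegRules} show that
\begin{equation}\label{EqBounds}
\epsilon\le|[w_k]|\le1\qquad\text{and}\qquad
\deg_j([w_k])\;\le\;\frac{\deg_j(C_n)+\deg_j([m])}{q^n}\;\le\;\deg_j(C)+1\quad\text{for all }j\le k.
\end{equation}

\step{4} \emph{Passing to the limit.} The ring $\CO/\varpi^j$ is finite and $\deg_j(C)<\infty$. So for fixed $j$ the vectors $[w_k]$ lie in finitely many classes modulo $\varpi^j$. By a diagonal argument, a subsequence converges in $\CE^r$. Subspaces of $\CE^r$ are closed, so the limit is $[w_\infty]$ for some $w_\infty\in N$. By \eqref{EqBounds} we have $w_\infty\ne0$ and $\deg_j([w_\infty])\le\deg_j(C)+1$ for all $j$. Since $C$ has entries in $R\open$, it follows from \eqref{EqMember} that $[w_\infty]\in R^r$. Thus $0\ne w_\infty\in M\cap N$.
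\end{proof}

\section{Chebotar\"ev for Arbitrary $F$-Isocrystals}\label{SectChebo}

\subsection{The Centralizer of $\tau$}

We work in Setup~\ref{Setup}. Let $P\subset G$ be the stabilizer of the slope filtration of $\omega(\CF)$. It then stabilizes the filtration by the subspaces $\bigoplus_{s'\le s}\omega^{s'}(\CM)$ for every $\CM\in\dal\CF\dar$. The $\omega^s(\CM)$ are the eigenspaces of $\tau$, so $Z_G(\tau)$ preserves them and is contained in $P$.

\begin{lemma}\label{LemmaStable}
For every $\CM\in\dal\CF\dar$ and every subobject $\CN\subset\CM_V$, the subspace $\omega(\CN)\subset\omega(\CM)$ is stable under $P$.
\end{lemma}

\begin{proof}
We may assume that $\CM_V/\CN$ has rank $c\ge1$. By the Pl\"ucker embedding, $\omega(\CN)$ has the same stabilizer as the hyperplane $\ker\bigl(\bigwedge^c\omega(\CM)\to\bigwedge^c\omega(\CM_V/\CN)\bigr)$. Replacing $\CM$ by $\bigwedge^c\CM$, we reduce to $c=1$. Let $\CM'\subset\CM$ be the largest subobject with $\CM'_V\subset\CN$. Since $\omega(\CM')$ is $G$-stable, we may divide by $\CM'$ and assume $\CM'=0$. By Theorem~\ref{ThmSlope} the largest generic slope $s$ of $\CM$ does not occur in $\CN$. So the hyperplane $\omega(\CN)$ is contained in the proper subspace $\bigoplus_{s'<s}\omega^{s'}(\CM)$. The two are therefore equal, and the latter is $P$-stable.
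\end{proof}

\begin{prop}\label{PropCentralizer}
The subgroup $\Gamma\tau^\BZ$ is Zariski-dense in $Z_G(\tau)$.
\end{prop}

\begin{proof}
Its closure lies in $Z_G(\tau)$. By Chevalley's theorem this closure is the stabilizer in $G$ of a line $\ell\subset\omega(\CM)$ for some $\CM\in\dal\CF\dar$. Being stable under $\tau$, the line lies in one $\omega^s(\CM)$. Being stable under $\pi_1(V)$, it comes from a subobject of $\gr_s\CM_V$ by \ref{PointCrew}. The preimage of this subobject in the slope filtration is a subobject $\CN\subset\CM_V$ with $\ell=\omega(\CN)\cap\omega^s(\CM)$. So $Z_G(\tau)$ stabilizes $\ell$ by Lemma~\ref{LemmaStable}.
\end{proof}

\begin{cor}\label{CorComponents}
We have $\tau\in G\open$, and the map $\Gamma\to G/G\open$ is surjective.
\end{cor}

\begin{proof}
Let $\CG\in\dal\CF\dar$ correspond to a faithful representation of $G/G\open$. On $\omega(\CG)$ the element $\tau$ has finite order. As $p^s$ is a root of unity only for $s=0$, it acts trivially. Now apply Proposition~\ref{PropCentralizer} to $\CG$, whose monodromy group is the finite group $G/G\open$.
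\end{proof}

\subsection{A Group Theoretic Formulation}

The rest of the proof is a statement about groups.

\begin{prop}\label{PropGroups}
Let $G\subset\GL_r$ be a closed subgroup over $\olK$, and let $\tau\in G$ be diagonalizable with eigenvalues in $p^\BQ$. Let $E/K$ be finite, and let $\Gamma\subset Z_G(\tau)\cap\GL_r(E)$ be a compact subgroup with Haar probability measure $\mu$. Assume that $\Gamma\tau^\BZ$ is Zariski-dense in $Z_G(\tau)$. Let $Y\subset G$ be Zariski-closed and conjugation invariant with $c(Y)=0$, and put
\[
\Sigma_n\;:=\;\{g\in\Gamma\colon g\tau^n\in Y\}.
\]
Then for every $\epsilon>0$ there is a compact open subset $\Omega\subset\Gamma$ with $\mu(\Omega)<\epsilon$ which contains $\Sigma_n$ for all sufficiently large $n$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
We use Setup~\ref{Setup} and ignore the points outside $V$, which have density zero. Let $Y_1$ be the union of the connected components of $G$ contained in $Y$. Then $Y_1$ and $Y\smallsetminus Y_1$ are closed and conjugation invariant, so we can treat them separately. By Lemma~\ref{LemmaFrob} and Corollary~\ref{CorComponents}, we have $\Frob_x(\CF)\subset Y_1$ if and only if $\Fr_x$ maps into $Y_1/G\open$ under the surjection $\pi_1(V)\to G/G\open$. By the classical Chebotar\"ev theorem these $x$ have density $c(Y)/\#(G/G\open)$.

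It remains to show that the density is zero when $c(Y)=0$. Proposition~\ref{PropGroups} applies by Proposition~\ref{PropCentralizer}. Given $\epsilon>0$, it provides $\Omega$ and $n_0$ with $\Sigma:=\bigcup_{n\ge n_0}\Sigma_n\subset\Omega$. The set $\Omega$ is a union of cosets of an open normal subgroup $\Delta\subset\Gamma$. The set $\Sigma$ is invariant under conjugation by $\Gamma$, because $\Gamma$ commutes with $\tau$. So the image of $\Sigma$ in $\Gamma/\Delta$ is conjugation invariant and has fewer than $\epsilon\cdot\#(\Gamma/\Delta)$ elements.

If $\Frob_x(\CF)\subset Y$ and $\deg(x)\ge n_0$, then $\rho(\Fr_x)\in\Sigma$ by Lemma~\ref{LemmaFrob}. Only finitely many points have degree less than $n_0$. Hence the classical Chebotar\"ev theorem for $\Gamma/\Delta$ bounds the upper density of $\{x\colon\Frob_x(\CF)\subset Y\}$ by $\epsilon$, which was arbitrary.
\end{proof}

\subsection{Proof of Proposition~\ref{PropGroups}}

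Let $X$ be the Zariski-closure of $\Gamma$. The following lemma is well known; the argument is of the type used by Furstenberg \cite{Furstenberg}.

\begin{lemma}\label{LemmaNull}
If $W\subset X$ is Zariski-closed and $\dim W<\dim X$, then $\mu(W\cap\Gamma)=0$.
\end{lemma}

\begin{proof}
Otherwise we may shrink $W$ so that it is minimal among the Zariski-closed sets meeting $\Gamma$ in positive measure. Its translates $\gamma W$ for $\gamma\in\Gamma$ are minimal too, so two distinct translates meet in a null set. They all have the same positive measure, hence there are only finitely many. Their union is closed and contains $\Gamma$, so it equals $X$. This contradicts $\dim W<\dim X$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropGroups}]
The connected components of $X$ cut $\Gamma$ into finitely many compact open pieces. So it suffices to fix one component $X_1=\gamma X\open$ with $\gamma\in\Gamma$, and to find a compact open set of arbitrarily small measure containing $\Sigma_n\cap X_1$ for all large $n$.

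\step{1} \emph{The set $X_1\tau^\BZ$ is not contained in $Y$.} Suppose it is, and put $L=Z_G(\tau)$ and $g=\gamma\tau$. The group $X\open\tau^\BZ$ has finite index in the dense subgroup $X\tau^\BZ$ of $L$, so its closure contains $L\open$. Since $X_1\tau^\BZ=gX\open\tau^\BZ$, we get $gL\open\subset Y$. Hence the morphism
\[
G\open\times L\open\longrightarrow G\open,\qquad(h,l)\longmapsto g^{-1}\,h\,gl\,h^{-1}
\]
has image in $g^{-1}Y$. Its differential at $(1,1)$ is $(\xi,\eta)\mapsto(\Ad(g^{-1})-1)\xi+\eta$.

Write $\Lie G=\bigoplus_s\Fg_s$, where $\Ad(\tau)$ acts on $\Fg_s$ by $p^s$. Then $\Fg_0=\Lie L$. The map $\Ad(\gamma)$ preserves each $\Fg_s$, and its eigenvalues have valuation $0$ because $\Gamma$ is compact. So the eigenvalues of $\Ad(g)$ on $\Fg_s$ have valuation $s$, and $\Ad(g^{-1})-1$ is invertible on $\Fg_s$ for $s\ne0$. The differential is therefore surjective, and the morphism is dominant. Thus $gG\open\subset Y$, contradicting $c(Y)=0$.

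\step{2} \emph{The leading term.} By Step~1 there is a regular function $\phi$ on $G$ which vanishes on $Y$ but not on all of $X_1\tau^\BZ$. Writing $\phi$ in matrix coordinates for an eigenbasis of $\tau$, we find finitely many regular functions $\phi_s$, indexed by $s\in\BQ$, with
\[
\phi(g\tau^n)\;=\;\sum_sp^{ns}\phi_s(g)\qquad\text{for all }g\in G\text{ and }n\in\BZ.
\]
Let $s$ be the smallest index for which $\phi_s$ is not identically zero on $X_1$. As $X_1$ is irreducible, the zeros of $\phi_s$ in $\Gamma\cap X_1$ form a null set by Lemma~\ref{LemmaNull}. So the measure of the compact open set
\[
\Omega_\delta\;:=\;\{g\in\Gamma\cap X_1\colon|\phi_s(g)|\le\delta\}
\]
tends to $0$ for $\delta\searrow0$. For $g\in\Sigma_n\cap X_1$ we have $\phi(g\tau^n)=0$, that is,
\[
\phi_s(g)\;=\;-\sum_{s'>s}p^{n(s'-s)}\phi_{s'}(g).
\]
The $\phi_{s'}$ are bounded on $\Gamma$, so the right hand side tends to $0$ for $n\to\infty$, uniformly in $g$. Hence for each $\delta>0$ we have $\Sigma_n\cap X_1\subset\Omega_\delta$ for all large $n$.
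\end{proof}

This completes the proof of Theorem~\ref{ThmMain}.

\begin{rem}
For constant $\CF$, \cite[Theorem~1.6]{HP} says more than Conjecture~\ref{MainConj}, namely that $c(Y_S)>0$ for every \emph{infinite} set $S$. We did not need this refinement. It follows from the Skolem--Mahler--Lech theorem \cite{Lech}, by which a linear recurrence sequence in characteristic zero with infinitely many zeros vanishes on an infinite arithmetic progression. Indeed, if $\CF$ is given by an automorphism $f$ of a vector space, then $G$ is the closure of $f^\BZ$ and $\Frob_x(\CF)=\{f^{\deg(x)}\}$. If $c(Y_S)=0$, choose a regular function $\phi$ which vanishes on $Y_S$ but on no entire component. The recurrence sequence $\phi(f^n)$ has infinitely many zeros, so $\phi$ vanishes on some $f^{a+b\BN}$ with $b\ge1$. The closure of this set is a coset of a closed subgroup of finite index in $G$, which is a contradiction.
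\end{rem}

\section{The Parabolicity Conjecture}\label{SectParabolic}

We recall a definition from \cite[\S\,7.1]{HP}. In a possibly non-connected reductive group, a \emph{maximal quasi-torus} is the common normalizer of a Borel subgroup and one of its maximal tori. In a general linear algebraic group, it is a closed subgroup which maps isomorphically onto a maximal quasi-torus of the quotient by the unipotent radical.

\begin{thm}\label{ThmParabolic}
In Setup~\ref{Setup}, the group $\Gr(\CF_V/V)$ equals the stabilizer $P\subset G$ of the slope filtration. If $\CF$ is semi-simple, then moreover the following hold.
\begin{enumerate}
\item\label{ThmParabolic_A} For every non-empty open $V'\subset U$, the subgroup $\Gr(\CF_{V'}/V')\subset G$ is parabolic.
\item\label{ThmParabolic_B} Maximal tori and maximal quasi-tori of $\Gr(\CF_V/V)$ are also such in $G$.
\end{enumerate}
\end{thm}

\begin{proof}
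The group $H=\Gr(\CF_V/V)=\Aut^\otimes(\omega|_{\dal\CF_V\dar})$ acts faithfully on $\omega(\CF)$ and preserves the slope filtration. So it is a closed subgroup of $P$. By Chevalley's theorem, $H$ is the stabilizer in $G$ of a line in some $\omega(\CM)$. This line is $H$-stable, hence of the form $\omega(\CN)$ for a subobject $\CN\subset\CM_V$. Lemma~\ref{LemmaStable} now gives $P\subset H$.

\medskip\noindent
\ref{ThmParabolic_A} If $\CF$ is semi-simple, then $G\open$ is reductive. A positive integer multiple of the grading $\omega=\bigoplus_s\omega^s$ is given by a cocharacter of $G$, and $P\cap G\open$ is the parabolic subgroup of $G\open$ attached to the resulting filtration. Apply this with $V\cap V'$ in place of $V$. Then $\Gr(\CF_{V'}/V')$ contains a parabolic subgroup, and so is parabolic.

\medskip\noindent
\ref{ThmParabolic_B} Since $P$ is parabolic, its Borel subgroups and maximal tori are also such in $G$. Let $T\subset P$ be a maximal quasi-torus. Let $B\subset P$ be the preimage of the Borel subgroup of the reductive quotient used to define $T$. Then $B$ is a Borel subgroup with maximal torus $T\open$, and both are normalized by $T$. So $T$ lies in their common normalizer $T'$ in $G$, which is a maximal quasi-torus of $G$ with $T'\cap G\open=T\open$. By the conjugacy of Borel pairs, $T$ meets every component of $P$. As $\Gamma\subset P$, it meets every component of $G$ by Corollary~\ref{CorComponents}. Therefore $T=T'$.
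\end{proof}

For overconvergent $\CF$, the equality $\Gr(\CF_V/V)=P$ is the form of D'Addezio's theorem used in \cite{HP}. For convergent $\CF$, part~\ref{ThmParabolic_A} is \cite[Conjecture~1.9]{HP}, which originates in a question of Pink. Part~\ref{ThmParabolic_B} gives statements (a) and (b) of \cite[Theorem~1.8]{HP}, and statements (c) and (d) there are special cases of Corollary~\ref{CorMain}.

\end{document}
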